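\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\kc}{{\mathcal C}}
\newcommand{\kg}{{\mathcal G}}
\newcommand{\ko}{{\mathcal O}}
\newcommand{\kp}{{\mathcal P}}
\newcommand{\kt}{{\mathcal T}}
\newcommand{\kz}{{\mathcal Z}}
\newcommand{\IA}{{\mathbb A}}
\newcommand{\IC}{{\mathbb C}}
\newcommand{\IF}{{\mathbb F}}
\newcommand{\IG}{{\mathbb G}}
\newcommand{\IP}{{\mathbb P}}
\newcommand{\IQ}{{\mathbb Q}}
\newcommand{\IZ}{{\mathbb Z}}
\newcommand{\bl}{{\boldsymbol\lambda}}
\newcommand{\bmu}{{\boldsymbol\mu}}
\newcommand{\bn}{{\boldsymbol\nu}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\GL}{GL}
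\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\gr}{gr}

\begin{document}
\title[Frobenius Traces]{Finite Linear Groups and Frobenius Traces on Hilbert Schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finite general linear or unitary group of degree $n$ in characteristic $p$. We prove that the centre of $\IZ[1/p][G]$ is the ring of Frobenius trace functions of vector bundles on the Hilbert scheme of $n$ points on $T^*\IG_m$, and that it is generated by tautological traces. This determines the centre in every non-defining characteristic and gives a presentation of its associated graded ring.
\end{abstract}

\maketitle

\section{Introduction}

This paper compares two rings, one attached to a finite group and one to a Hilbert scheme. Fix a prime $p$ and an integer $q=\pm p^e$, $e\geq1$, and put $R=\IZ[1/p]$.

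Let $G_n=\GL_n(\IF_q)$ if $q>0$, and let $G_n\subset\GL_n(\IF_{q^2})$ be the unitary group if $q<0$. The first ring is the centre $\kc(G_n)$ of $R[G_n]$, that is, the ring of $R$-valued class functions under convolution. It is filtered by the submodules $\kc^{\leq r}(G_n)$ of functions supported on $\{g\,|\,\rk(g-1)\leq r\}$.

The second ring comes from the surface $X=\IG_m\times\IA^1$ over $R$ and its \'etale symplectic endomorphism
$$F(x,y)=(x^q,q^{-1}y).$$
Let $H=\Hilb^n(X)$, and let $H^\circ$ be the open set of those $\xi$ for which $F|_\xi$ is a closed immersion. Taking images defines a morphism $F:H^\circ\to H$. A {\em Frobenius bundle} is a vector bundle $E$ on $H$ with a homomorphism $\varphi:F^*E\to E|_{H^\circ}$. Its {\em trace function} is $t_E(\xi)=\tr(\varphi|E_\xi)$, defined on the set $H(\IC)^F$ of complex fixed points. The trace functions form an $R$-algebra $\kt_n$. At a fixed point, both the function $x$ and the pull-back by $F$ act on the $n$-dimensional space $\ko_\xi$. We call
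\begin{equation}\label{eq:taut}
\xi\longmapsto\tr\big(x^jF^d\,\big|\,\Lambda^m\ko_\xi\big),\qquad j\in\IZ,\quad d,m\geq1,
\end{equation}
a {\em tautological trace} of degree $dm$.

\begin{theorem}\label{th:Main}---
There is a bijection $\xi\mapsto\chi_\xi$ from $H(\IC)^F$ to the set of irreducible characters of $G_n$ such that the central characters $\sum_g z_g\,g\mapsto\sum_g z_g\chi_\xi(g)/\chi_\xi(1)$ define an isomorphism of $R$-algebras
$$\kc(G_n)\lra\kt_n.$$
The algebra $\kt_n$ is generated by the tautological traces. More precisely, $\kc^{\leq r}(G_n)$ corresponds to the $R$-span of their products of total degree at most $r$.
\end{theorem}

Over $\IC$ both sides are products of fields, so the content of the theorem is integral. It holds at all primes $\ell\neq p$, including $\ell\leq n$. We deduce that $\kc(G_n)$ is a quotient of the ring of invariants of two $n\times n$ matrices (Corollary \ref{co:Matrices}). We also give generators and relations for its associated graded ring (Corollary \ref{co:Graded}).

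The model is the theorem of Lehn and Sorger \cite{LS}, which identifies the graded centre of $\IZ[S_n]$ with $H^*(\Hilb^n(\IA^2_\IC);\IZ)$; see also Vasserot \cite{Vasserot}, and Wang \cite{Wang} for wreath products. Tautological traces take the place of symmetric polynomials in Jucys--Murphy elements, which give the centre for symmetric groups \cite{FH,Murphy} and for Hecke algebras \cite{FG,HMSW}. For $G_n$, stability in $n$ of the structure constants was proved by Wan and Wang \cite{WW} and by Kannan and Ryba \cite{KR}. Wan and Wang conjectured that the stable graded centre of $\GL_n(\IF_q)$ is, over $\IQ$, the polynomial ring on the single cycle class sums. We obtain polynomiality already over $R$, with other generators. Descriptions by Frobenius fixed points are known for the endomorphism ring of the Gelfand--Graev representation, which sees only the generic characters \cite{BK,Helm,LiShotton,Eteve}. Our results say nothing about the prime $p$.

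The proof has two steps. First we show that every trace function comes from an $R$-valued class function. For this we combine Haiman's theorem on the isospectral Hilbert scheme with a trace formula of Dwork type. Then we show, by computing a determinant as in \cite{LS}, that the tautological traces already give all class functions.

\section{The centre of the group ring $R[G_n]$}

We use the notation of \cite{Macdonald} for symmetric functions. A cell $(i,j)$ of a partition $\lambda$ has content $c=j-i$ and hook length $h$. We put $c(\lambda)=\sum c$ and $B_\lambda(v)=\sum v^c$, both summed over the cells. Let $\eps$ be the sign of $q$.

Fix an isomorphism of $\overline\IF_p^\times$ with $A=\IZ_{(p)}/\IZ$, and let $M$ be the group of complex roots of unity of order prime to $p$. Let $\Omega$ be the set of orbits of $a\mapsto qa$ on $A$, and $\Theta$ the set of orbits of $\zeta\mapsto\zeta^q$ on $M$. The orbit $\{0\}\in\Omega$ is denoted by $0$, and $q_f=q^{|f|}$ for any orbit $f$. The subgroups $A_k$ and $M_k$ fixed by the $k$-th iterates have order $|q^k-1|=\eps^k(q^k-1)$. They are dual under the pairings
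$$\langle\zeta,a\rangle_k=\zeta^{(q^k-1)a},$$
for which the inclusions $M_d\subset M_k$ are dual to the norm maps $A_k\to A_d$.

For each $f\in\Omega$ take an infinite set $W_f$ of variables of degree $|f|$, and let
$$\kp=R\big[e_m(W_f)\,\big|\,f\in\Omega,\ m\geq1\big]=\bigoplus_{n\geq0}\kp_n.$$
Each $\kp_n$ is free of finite rank. For $a\in A_k$ with orbit $f$ put $p_k(a)=p_{k/|f|}(W_f)$. For $\zeta\in M_k$ with orbit $\theta$ put
\begin{equation}\label{eq:Fourier}
p_{k/|\theta|}(Y_\theta):=\hat p_k(\zeta):=\sum_{a\in A_k}\langle\zeta,a\rangle_k^{-1}p_k(a).
\end{equation}
These elements freely generate $\kp\otimes\IC$, and we regard them as power sums in new alphabets $Y_\theta$. For partition valued functions $\bmu$ on $\Omega$ and $\bl$ on $\Theta$ with finite support, let
$$P_\bmu=\prod_f q_f^{-n(\bmu(f))}P_{\bmu(f)}(W_f;q_f^{-1}),\qquad s_\bl=\prod_\theta s_{\bl(\theta)}(Y_\theta)$$
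be the products of Hall--Littlewood and of Schur functions. Write $\|\bmu\|$ and $\|\bl\|$ for their degrees. The $P_\bmu$ form an $R$-basis of $\kp$.

The conjugacy classes of $G_n$ are indexed by the $\bmu$ with $\|\bmu\|=n$, where $\bmu(f)$ is the Jordan type at any eigenvalue in $f$. Let $K_\bmu$ be the class sum. On this class $\rk(g-1)=n-\ell(\bmu(0))$.

\begin{theorem}[Green, Kawanaka]\label{th:Green}---
The linear map $K_\bmu\mapsto P_\bmu$ takes the irreducible characters of $G_n$, up to sign, bijectively to the $s_\bl$ with $\|\bl\|=n$.
\end{theorem}

\begin{proof}
See \cite{Macdonald}, Chapter IV, for $q>0$, and \cite{TV} for $q<0$. There the transform (\ref{eq:Fourier}) has a factor $(-1)^{k-1}$ and the inverse pairing. This only permutes the $s_\bl$ up to sign.
\end{proof}

We normalize this map to an isomorphism of $R$-modules
$$\Phi:\kc(G_n)\lra\kp_n,\qquad K_\bmu\longmapsto(-\eps)^nq^{\binom n2}P_\bmu.$$
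It sends the unit element to $(-\eps)^ne_n(W_0)$. For $|v|>1$ let $\rho_v$ be the specialization $p_r\mapsto1/(1-v^r)$. Fourier inversion and the Cauchy identity give
\begin{equation}\label{eq:U}
U:=\sum_{n\geq0}(-\eps)^ne_n(W_0)
=\exp\Big(\sum_{k\geq1}\sum_{\zeta\in M_k}\frac{\hat p_k(\zeta)}{k(1-q^k)}\Big)
=\sum_\bl d_\bl s_\bl,
\end{equation}
where
$$d_\bl=\prod_\theta\rho_{q_\theta}(s_{\bl(\theta)}),\qquad\rho_v(s_\lambda)=\frac{v^{n(\lambda)}}{\prod(1-v^h)}.$$
The unit element is the sum of the primitive central idempotents of $\IC[G_n]$, and each of them is a multiple of an irreducible character. Hence their images under $\Phi$ are the $d_\bl s_\bl$. Let $\chi_\bl$ be the character of the representation on which $\Phi^{-1}(d_\bl s_\bl)$ acts as the identity.

Central characters now identify $\kc(G_n)$ with a ring $\kz_n$ of functions on $\{\bl\,|\,\|\bl\|=n\}$. For any complex function $t$ on this set,
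\begin{equation}\label{eq:criterion}
t\in\kz_n\quad\Longleftrightarrow\quad[t]:=\sum_{\|\bl\|=n}t(\bl)\,d_\bl s_\bl\in\kp_n.
\end{equation}

\begin{remark}\label{re:unit}---
If all values of $t\in\kz_n$ lie in $R^\times$, then $t$ is a unit of $\kz_n$. Indeed, multiplication by $t$ on this free $R$-module has determinant $\prod_\bl t(\bl)$.
\end{remark}

\section{Fixed points on the Hilbert scheme}

At a point $(\zeta,0)\in X(\IC)$ with $\zeta\in M$ we use the formal coordinates $u=\log(x/\zeta)$ and $y$. In these coordinates at $\zeta$ and at $\zeta^q$, the map $F$ is
$$(u,y)\longmapsto(qu,q^{-1}y).$$
For a partition $\lambda$ let $\xi_\lambda$ be the monomial subscheme of the $(u,y)$-plane whose coordinate ring has basis $u^{j-1}y^{i-1}$, $(i,j)\in\lambda$. Let $\xi_\bl\subset X_\IC$ be the subscheme that equals $\xi_{\bl(\theta)}$ at $(\zeta,0)$ for all $\theta$ and all $\zeta\in\theta$. We also write $\bl(\zeta)=\bl(\theta)$.

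\begin{proposition}\label{pr:fixed}---
The set $H(\IC)^F$ consists of the $\xi_\bl$ with $\|\bl\|=n$. For $j\in\IZ$ and $k\geq1$,
\begin{equation}\label{eq:trace}
\tr(x^jF^k|\ko_{\xi_\bl})=\sum_{\zeta\in M_k}\zeta^jB_{\bl(\zeta)}(q^k).
\end{equation}
\end{proposition}

\begin{proof}
The support of a fixed subscheme is permuted by $F$, so it consists of points $(\zeta,0)$ with $\zeta\in M$. If $\zeta$ has period $d$, the ideal at this point is invariant under $(u,y)\mapsto(tu,t^{-1}y)$ for $t=q^d$, and hence for all $t$ by Zariski density. Each weight space of $\IC[u,y]$ is a free $\IC[uy]$-module generated by a monomial, and the ideal contains a power of $uy$. So the ideal is monomial, and $F$ carries it to the same monomial ideal at the next point of the orbit. The converse is clear. Finally, $F^k$ preserves the summand of $\ko_{\xi_\bl}$ at $\zeta$ exactly if $\zeta\in M_k$, and there $x^jF^k$ is triangular in the monomial basis.
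\end{proof}

The bijection of Theorem \ref{th:Main} is $\xi_\bl\mapsto\chi_\bl$. From now on $\kt_n$ and $\kz_n$ are rings of functions on the same set.

For $f\in\Omega$ choose $a\in f$ and an integer $j\geq0$ that represents $(q_f-1)a$ modulo $q_f-1$. Let
$$c_{f,m}(\bl)=\tr\big(x^jF^{|f|}\,\big|\,\Lambda^m\ko_{\xi_\bl}\big),$$
and let $\ev_n$ be the homomorphism from $\kp\otimes\IC$ to functions on $H(\IC)^F$ with $e_m(W_f)\mapsto c_{f,m}$.

\begin{proposition}\label{pr:ev}---
The map $\ev_n$ is independent of the choices and satisfies
\begin{equation}\label{eq:ev}
\ev_n\big(\hat p_k(\zeta)\big)(\bl)=\eps^k(q^k-1)B_{\bl(\zeta)}(q^k).
\end{equation}
The module $\ev_n(\kp_{\leq r})$ is the $R$-span of the products of tautological traces of total degree at most $r$. It is contained in $\kt_n$.
\end{proposition}

\begin{proof}
On $\ko_\xi$ we have $Fx=x^qF$, so that
$$(x^jF^d)^r=x^{j(q^{dr}-1)/(q^d-1)}F^{dr}.$$
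By (\ref{eq:trace}), $\ev_n$ therefore sends $p_k(a)$ to $\sum_\zeta\langle\zeta,a\rangle_kB_{\bl(\zeta)}(q^k)$. This gives the independence and (\ref{eq:ev}). For arbitrary $j$ and $d$, let $f$ be the orbit of $a=j/(q^d-1)$. The same formula shows that $\tr(x^jF^d)^r=\ev_n(p_{dr}(a))$. Hence (\ref{eq:taut}) is the image of the $m$-th elementary symmetric function in the $(d/|f|)$-th powers of the variables $W_f$, which lies in $\kp_{dm}$.

The tautological bundle $\ko^{[n]}$, with fibres $\ko_\xi$, is a Frobenius bundle under pull-back of functions. On $(\Lambda^m\ko^{[n]})^{\otimes d}$ compose the induced map with the cyclic permutation of the factors and with $\Lambda^m(x^j)$ on the first factor. The resulting Frobenius bundle has trace function (\ref{eq:taut}).
\end{proof}

\section{An integral trace formula}

Let $O=R[x_1^{\pm1},\ldots,x_n^{\pm1}]$. A {\em Frobenius module} is a finitely generated $O\rtimes S_n$-module $N$ with an additive map $\varphi:N\to N$ that commutes with $S_n$ and satisfies
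$$\varphi(gm)=g(x_1^q,\ldots,x_n^q)\,\varphi(m)\qquad(g\in O,\ m\in N).$$
For $\sigma\in S_n$, the map $\sigma\varphi$ is semilinear over the endomorphism $F_\sigma^*:x_i\mapsto x_{\sigma(i)}^q$ of $O$. Let $T_\sigma\subset(\IC^\times)^n$ be the finite group of its fixed points. If we choose an index in each cycle $\gamma$ of $\sigma$, the corresponding coordinates $z_\gamma$ identify $T_\sigma$ with $\prod_\gamma M_{|\gamma|}$. For $z\in T_\sigma$ put
$$t_N(\sigma,z)=\sum_i(-1)^i\tr\big(\sigma\varphi\,\big|\,\Tor_i^O(N,\IC_z)\big),$$
and define
\begin{equation}\label{eq:ch}
\ch(N)=\frac1{n!}\sum_{\sigma\in S_n}\frac1{|T_\sigma|}\sum_{z\in T_\sigma}t_N(\sigma,z)\prod_\gamma\hat p_{|\gamma|}(z_\gamma)\ \in\ \kp_n\otimes\IC.
\end{equation}

\begin{proposition}\label{pr:Dwork}---
For every Frobenius module $N$ one has $\ch(N)\in\kp_n$.
\end{proposition}

\begin{proof}
Write $N$ as a quotient of a free $O\rtimes S_n$-module of finite rank, and lift $\varphi$ by choosing lifts of its values on a basis. The kernel is again a Frobenius module, and $\ch$ is additive. Since $O$ has finite global dimension, we may assume that $N$ is projective over $O$.

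We shall use Frobenius modules with coefficients in a polynomial ring $B$ over $R$, that is, with $O$ replaced by $B\otimes O$ and with $B$-linear $\varphi$ and $S_n$-action.

\medbreak\noindent{\em Claim: If such a module $N$ is projective over $B\otimes O$, then}
\begin{equation}\label{eq:average}
\frac1{n!}\sum_\sigma\frac1{|T_\sigma|}\sum_{z\in T_\sigma}\tr(\sigma\varphi|N_z)\in B.
\end{equation}

We use Dwork's operator \cite{Dwork} in the algebraic form given by Anderson \cite{Anderson}. Let $C$ be the $B$-linear map that sends $x^\alpha$ to $x^{\alpha/q}$ if $\alpha\in q\IZ^n$, and to $0$ otherwise. It satisfies $C(g(x^q)g')=gC(g')$. So $\psi(l)=C\circ l\circ\varphi$ defines a $B$-linear operator on the dual module $N^\vee$. This operator commutes with $S_n$, and
$$(\sigma^{-1}\psi)(l)=\sigma^{-1}\circ C\circ l\circ\sigma\varphi.$$
By a {\em core} of an operator we mean a finitely generated stable $B$-submodule $V$ into which every element is sent by some power of the operator. Let $K$ be the fraction field of $B$. The trace on $V\otimes_BK$ does not depend on the core, because for two cores $V,V'$ the operator is nilpotent on $(V+V')/V$.

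Fix $\sigma$. Suppose first that $N$ is free with basis $e_i$, and that $\sigma\varphi$ has matrix $(g_{ij})$. Let $D$ bound the maximum norm of the exponents in this matrix. Then $\sigma^{-1}\psi$ sends $x^\alpha e_i^\vee$ to a combination of elements $x^\beta e_j^\vee$ with $|\beta|\leq(|\alpha|+D)/2$. Hence the $x^\alpha e_i^\vee$ with $|\alpha|\leq D$ span a core, and all other diagonal matrix entries vanish. The diagonal entry at $x^\alpha e_i^\vee$ is the coefficient of $F_\sigma^*(x^\alpha)/x^\alpha$ in $g_{ii}$. As $\alpha$ varies, these monomials run exactly once through the characters that are trivial on $T_\sigma$. Therefore
\begin{equation}\label{eq:Dwork}
\tr(\sigma^{-1}\psi)=\frac1{|T_\sigma|}\sum_{z\in T_\sigma}\tr(\sigma\varphi|N_z).
\end{equation}
If $N$ is only projective, add a complement on which the semilinear map is zero, and intersect the core with $N^\vee$. Thus cores exist and (\ref{eq:Dwork}) holds in general.

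Now let $V$ be the sum of the $S_n$-translates of a core of $\psi$. It is a core of every $\sigma^{-1}\psi$. So the left hand side of (\ref{eq:average}) is the trace of $\psi$ on $(V\otimes_BK)^{S_n}$. The eigenvalues of $\psi$ on $V\otimes_BK$ are integral over $B$, and $B$ is normal. This proves the claim.

\medbreak
It suffices to show that $\ch(N)$ has coefficients in $R$ whenever all but finitely many variables in $\bigcup W_f$ are set to zero. Let $B$ be the polynomial ring in the remaining ones. For each of them, say $w\in W_f$, put $d=|f|$, and choose $a\in f$ and an integer $j$ representing $-(q^d-1)a$. Let $L_w$ be the free $B[x^{\pm1}]$-module with basis $e_1,\ldots,e_d$ and the semilinear map
$$\varphi e_i=e_{i+1}\quad(i<d),\qquad\varphi e_d=wx^je_1.$$
At $\zeta\in M_k$, the trace of $\varphi^k$ on $L_w$ is zero unless $d$ divides $k$. In that case it is $w^{k/d}\sum_{a'\in f}\langle\zeta,a'\rangle_k^{-1}$. So on $L=\bigoplus_wL_w$ this trace is $\hat p_k(\zeta)$. On the exterior tensor power $L^{\boxtimes n}$, the trace of $\sigma\varphi$ at $z\in T_\sigma$ is then $\prod_\gamma\hat p_{|\gamma|}(z_\gamma)$. The claim for $N\otimes_OL^{\boxtimes n}$ finishes the proof.
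\end{proof}

\section{The isospectral Hilbert scheme}

We recall two results; they are combined in the same way in \cite{Haiman2}. Let $D_v$ denote pull-back by $(u,y)\mapsto(vu,v^{-1}y)$.

\begin{theorem}[Haiman]\label{th:Haiman}---
The reduced fibre product of $\Hilb^m(\IA^2_\IC)$ and $(\IA^2_\IC)^m$ over the symmetric power is irreducible, and it is finite and flat over the Hilbert scheme. The coordinate ring $Q_\lambda$ of its fibre over $\xi_\lambda$ satisfies
\begin{equation}\label{eq:Haiman}
\frac1{m!}\sum_{\pi\in S_m}\tr(\pi D_v|Q_\lambda)\prod_\gamma(1-v^{|\gamma|})p_{|\gamma|}
=v^{-n(\lambda)}\prod(1-v^h)\;s_\lambda,
\end{equation}
where $\gamma$ runs through the cycles of $\pi$.
\end{theorem}

\begin{proof}
See \cite{Haiman1}. The bigraded Frobenius characteristic of $Q_\lambda$ is the modified Macdonald polynomial, and (\ref{eq:Haiman}) is its specialization at $(v,v^{-1})$.
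\end{proof}

The eigenvalues of $D_v$ on the cotangent space of the Hilbert scheme at $\xi_\lambda$ are $v^h$ and $v^{-h}$, one pair for each cell \cite{ES}.

\begin{theorem}[Lefschetz formula]\label{th:Lefschetz}---
Let $g$ be an automorphism of a smooth projective complex variety, and let $\kg$ be a coherent sheaf with a map $g^*\kg\to\kg$. Assume that $\det(1-g|T^*_\xi)\neq0$ at every fixed point $\xi$ in the support of $\kg$. Then, summing over these points,
$$\sum_i(-1)^i\tr\big(g|H^i(\kg)\big)=\sum_\xi\frac{\sum_i(-1)^i\tr\big(g|\Tor_i(\kg,\IC_\xi)\big)}{\det(1-g|T^*_\xi)}.$$
\end{theorem}

\begin{proof}
See \cite{SGA5}, Expos\'e III, \S6. The local terms vanish off the support.
\end{proof}

\begin{proposition}\label{pr:Main}---
Every trace function lies in $\kz_n$.
\end{proposition}

\begin{proof}
Let $E$ be a Frobenius bundle. Let $I\subset H\times X^n$ be the reduced closure of the locus where $\xi$ consists of the $n$ given points and these are distinct. On $I$ the ideal of $\xi$ contains the product of the ideals of the $n$ points. So $I$ is closed in the relative Hilbert scheme of a finite $X^n$-scheme, and is proper over $X^n$. Over $\IC$ it is an open part of the scheme in Theorem \ref{th:Haiman}.

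Consider the symmetric function
$$\delta=\prod_{i<j}\frac{x_i^q-x_j^q}{x_i-x_j}\in O.$$
Where $\delta\neq0$, the \'etale map $F$ is injective on the support of $\xi$. Hence $F$ induces an $S_n$-equivariant morphism from the open set $\{\delta\neq0\}\subset I$ to $I$.

At $z\in T_\sigma$ the value of $\delta$ is a power of $q$ up to sign. Indeed, $\zeta\mapsto\zeta^q$ permutes the coordinates of $z$, so the factors with $z_i\neq z_j$ have product $\pm1$. The other factors are $qz_i^{q-1}$, and $\prod_{\zeta\in\theta}\zeta^{q-1}=1$. In particular, evaluation at the cycle of $\xi_\bl$ defines a function $\delta(\bl)$ with values in $R^\times$.

Let $K(y)$ be the Koszul complex of $y_1,\ldots,y_n$. The group $S_n$ permutes its generators, and $F$ multiplies them by $q^{-1}$. The hypercohomology groups $H^i(I,E\otimes K(y))$ are finitely generated over $O[y_1,\ldots,y_n]$ and killed by the $y_j$, so they are finitely generated over $O$. Almost all of them vanish. Pull-back defines semilinear maps
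$$\varphi:H^i(I,E\otimes K(y))\lra H^i(I,E\otimes K(y))[\delta^{-1}].$$
These extend to endomorphisms after inverting all the $\delta(x^{q^s})$, $s\geq0$, none of which vanishes on any $T_\sigma$. Let $N^i$ be the image of $H^i(I,E\otimes K(y))$ in this localization. For all large $r$, each $(N^i,\delta^r\varphi)$ is a Frobenius module.

\medbreak\noindent{\em Claim: For $z\in T_\sigma$, the sum $\sum_i(-1)^it_{N^i}(\sigma,z)$ equals
\begin{equation}\label{eq:local}
\delta(z)^r\prod_\gamma(1-q^{|\gamma|})(1-q^{-|\gamma|})\sum_\bl t_E(\bl)\prod_\theta
\frac{\tr(\pi_\theta D_{q_\theta}|Q_{\bl(\theta)})}{\prod(1-q_\theta^h)(1-q_\theta^{-h})}.
\end{equation}
Here $\xi_\bl$ runs through the fixed points with cycle $\sum_i(z_i,0)$, and $\pi_\theta$ is the restriction of $\sigma^{|\theta|}$ to $\{i\,|\,z_i=\zeta\}$ for some $\zeta\in\theta$.}

Let $\hat I$ be the base change of $I$ to the completed local ring of $X^n_\IC$ at $(z,0)$. Let $\hat H$ be the base change of $H$ to the completed local ring of the symmetric power at the image of this point. In the coordinates $u_i,y_i$ the map $\sigma F$ is linear, so it acts on the Koszul complex $K(u)$, which computes $\Tor^O(-,\IC_z)$. By flat base change and the hypercohomology spectral sequence, the sum in question is $\delta(z)^r$ times the alternating trace on $H^*(\hat I,E\otimes K(u,y))$.

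The coordinates identify $\hat I\to\hat H$ with the corresponding base change of a product of the maps in Theorem \ref{th:Haiman}. There is one factor for each $\zeta$, with $m=m_\zeta$ the multiplicity of $\zeta$ in $z$. So the direct image of $E\otimes K(u,y)$ is a bounded complex of vector bundles on $\hat H$. Its cohomology sheaves are supported on the closed fibre. We may therefore regard them as coherent sheaves on $\prod_\zeta\Hilb^{m_\zeta}(\IP^2)$, where $F$ acts linearly on the planes and permutes the factors.

Apply Theorem \ref{th:Lefschetz} to these sheaves and take the alternating sum. The numerator at $\xi_\bl$ is the alternating trace on the fibre of the complex. This fibre is the tensor product of $E_{\xi_\bl}$, of $\bigotimes_\zeta Q_{\bl(\zeta)}$, and of the exterior algebra on the Koszul generators. The three traces are $t_E(\bl)$, $\prod_\theta\tr(\pi_\theta D_{q_\theta}|Q_{\bl(\theta)})$ and $\prod_\gamma(1-q^{|\gamma|})(1-q^{-|\gamma|})$. The denominator is $\prod_\theta\det(1-D_{q_\theta}|T^*_{\xi_{\bl(\theta)}})$. This proves the claim.

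\medbreak
Insert (\ref{eq:local}) into (\ref{eq:ch}) and collect the terms belonging to one $\bl$. There are $n!/\prod m_\zeta!$ possible $z$. For each of them $\sigma$ runs through a coset of $\prod_\zeta S_{m_\zeta}$, and $(\pi_\theta)_\theta$ is equidistributed in $\prod_\theta S_{|\bl(\theta)|}$. Cycles of $\pi_\theta$ of length $s$ correspond to cycles of $\sigma$ of length $k=s|\theta|$, and each contributes
$$\frac{(1-q^k)(1-q^{-k})}{|q^k-1|}\,\hat p_k(\zeta)=|q|^{-k}(1-q_\theta^s)\,p_s(Y_\theta).$$
Thus (\ref{eq:Haiman}) applies. Since $\sum h=|\lambda|+n(\lambda)+n(\lambda')$, we have
$$\frac{v^{-n(\lambda)}\prod(1-v^h)}{\prod(1-v^h)(1-v^{-h})}=(-v)^{|\lambda|}v^{c(\lambda)}\rho_v(s_\lambda).$$
Altogether,
$$\sum_i(-1)^i\ch(N^i)=[\eta\,\delta^r\,t_E],\qquad
\eta(\bl)=|q|^{-n}\prod_\theta(-q_\theta)^{|\bl(\theta)|}q_\theta^{c(\bl(\theta))}.$$
By Proposition \ref{pr:Dwork} and (\ref{eq:criterion}), $\eta\delta^rt_E\in\kz_n$ for all large $r$. For the trivial bundle this says that $\eta\delta^r\in\kz_n$, and this element is a unit by Remark \ref{re:unit}. Hence $t_E\in\kz_n$.
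\end{proof}

\section{Proof of Theorem \ref{th:Main}}

Propositions \ref{pr:ev} and \ref{pr:Main} give, for all $n$,
\begin{equation}\label{eq:chain}
\ev_n(\kp)\subset\kt_n\subset\kz_n.
\end{equation}
It remains to show that $\ev_n(\kp_{\leq r})$ corresponds exactly to $\kc^{\leq r}(G_n)$. We compare $\ev_n$ with multiplication by the series $U$ of (\ref{eq:U}). For a single alphabet this comparison is a special case of the plethystic formulas of Garsia and Tesler \cite{GT}. Define a homogeneous operator on $\kp\otimes\IC$ by
$$\Gamma_0(s_\bl)=\eps^{\|\bl\|}\prod_\theta(-1)^{|\bl(\theta)|}q_\theta^{-c(\bl(\theta))}\;s_\bl.$$

\begin{proposition}\label{pr:Gamma}---
There is an $R$-linear automorphism $\Gamma$ of $\kp$ which maps each $\kp_{\leq r}$ onto itself, has leading part $\Gamma_0$, and satisfies
\begin{equation}\label{eq:Gamma}
U\cdot b=\sum_{n\geq0}[\ev_n(\Gamma b)]\qquad\text{for all }b\in\kp.
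\end{equation}
\end{proposition}

\begin{proof}
We first construct $\Gamma$ over $\IC$, using the $q$-analogue of the shifted Schur functions of \cite{OO}.

\medbreak\noindent{\em Claim: For $|v|>1$ and every partition $\kappa$ there is a symmetric function $t_\kappa$ with leading part $(-1)^{|\kappa|}v^{-c(\kappa)}s_\kappa$ whose value at $p_r=(v^r-1)B_\lambda(v^r)$ is $\rho_v(s_{\lambda/\kappa})/\rho_v(s_\lambda)$ for all $\lambda$.}

Take $N\geq\max(|\kappa|,\ell(\lambda))$, and put $l_i=\lambda_i+N-i$ and $k_j=\kappa_j+N-j$. With $g_k(x)=\prod_{s=0}^{k-1}(1-v^{-s}x)$ we have $\rho_v(h_{l-k})=g_k(v^l)\rho_v(h_l)$ for all $k,l\geq0$. The Jacobi--Trudi formula gives
$$\frac{\rho_v(s_{\lambda/\kappa})}{\rho_v(s_\lambda)}=\frac{\det\big(g_{k_j}(v^{l_i})\big)}{\det\big(g_{N-j}(v^{l_i})\big)}.$$
This is a symmetric polynomial in the numbers $z_i=v^{l_i-N+1}$. Comparing leading coefficients of the $g_k$, its leading part is
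$$\prod_{\text{cells of }\kappa}\big(-v^{-(N-1+c)}\big)\cdot s_\kappa(v^{N-1}z)=(-1)^{|\kappa|}v^{-c(\kappa)}s_\kappa(z).$$
Moreover, $p_r(z)-(v^r-1)B_\lambda(v^r)$ does not depend on $\lambda$. This yields a function $t_\kappa$ that works for all $\lambda$ of length at most $N$. The corresponding points $z$ are Zariski dense in $\IC^N$, so there is only one such function of degree at most $N$. Hence $t_\kappa$ does not depend on $N$, and the claim follows.

\medbreak
Multiplying (\ref{eq:U}) by $\prod_\theta s_{\kappa(\theta)}(Y_\theta)$ replaces each coefficient $\rho_{q_\theta}(s_{\bl(\theta)})$ by $\rho_{q_\theta}(s_{\bl(\theta)/\kappa(\theta)})$. Let $\Gamma$ send this product of Schur functions to $\prod_\theta t_{\kappa(\theta)}$, where in the factor $\theta$ we take $v=q_\theta$ and substitute $\eps^{r|\theta|}p_r(Y_\theta)$ for $p_r$. By the claim and (\ref{eq:ev}), equation (\ref{eq:Gamma}) holds on $\kp\otimes\IC$, and $\Gamma$ has leading part $\Gamma_0$. In particular, $\Gamma$ is invertible on $\kp_{\leq r}\otimes\IC$, and its determinant is a power of $q$ up to sign.

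Let $b'\in\kp_{\leq r}$. By (\ref{eq:Gamma}), (\ref{eq:chain}) and (\ref{eq:criterion}), all homogeneous components of $U\cdot\Gamma^{-1}b'$ lie in $\kp$. The series $U$ has components in $\kp$ and constant term $1$, so $\Gamma^{-1}b'\in\kp$. Thus $\Gamma^{-1}$ is an endomorphism of the free $R$-module $\kp_{\leq r}$ whose determinant is a unit. It is therefore an automorphism.
\end{proof}

By the proposition, the elements $[t]$ with $t\in\ev_n(\kp_{\leq r})$ are exactly the components of degree $n$ of the series in $U\cdot\kp_{\leq r}$. They are spanned by the products
$$e_{n-k}(W_0)\,P_\bn,\qquad k=\|\bn\|\leq\min(r,n).$$
Expand such a product by the Pieri rule (\cite{Macdonald}, III (3.2)). It involves only those $P_\bmu$ for which $\bmu$ arises from $\bn$ by adding a vertical strip of $n-k$ cells to $\bn(0)$. Then $\ell(\bmu(0))\geq n-k$, so $K_\bmu\in\kc^{\leq k}(G_n)$.

Equality $\ell(\bmu(0))=n-k$ occurs only if $k+\ell(\bn(0))\leq n$, and then only for the function $\bmu=\bn^+$ with $\bn^+(0)=\bn(0)+(1^{n-k})$. The Hall--Littlewood Pieri coefficient of this term is $1$. With our normalizations, $\ev_n(\Gamma P_\bn)$ therefore corresponds to
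\begin{equation}\label{eq:leading}
(-\eps)^k\,q^{\binom{k+1}2-nk}\,K_{\bn^+}\quad\text{modulo }\kc^{\leq k-1}(G_n),
\end{equation}
where $K_{\bn^+}=0$ if $k+\ell(\bn(0))>n$. Every class with $\rk(g-1)=k$ equals $\bn^+$ for exactly one $\bn$ with $\|\bn\|=k$. By induction on $r$, $\ev_n(\kp_{\leq r})$ corresponds to $\kc^{\leq r}(G_n)$. For $r=n$ this shows that both inclusions in (\ref{eq:chain}) are equalities. Theorem \ref{th:Main} is proved.\qed

\medbreak
The analogue of the presentation at the end of \cite{LS} is as follows.

\begin{corollary}\label{co:Graded}---
There is an isomorphism of graded rings
$$\gr\kc(G_n)\cong\kp\big/\big(\Gamma_0P_\bn\ \big|\ \|\bn\|+\ell(\bn(0))>n\big)$$
under which $c_{f,m}$ corresponds to $e_m(W_f)$. The listed relations form an $R$-basis of the ideal. The stable graded centre of \cite{WW} becomes isomorphic to the polynomial ring $\kp$ after inverting $p$.
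\end{corollary}

\begin{proof}
The first two assertions follow from (\ref{eq:leading}). Rescaling degree $k$ by $q^{nk}$ is a ring automorphism, and it makes the coefficient in (\ref{eq:leading}) independent of $n$. So the structure constants of $\kp$ in the basis $(-\eps)^kq^{-\binom{k+1}2}\Gamma_0P_\bn$, $k=\|\bn\|$, are those of $\gr\kc(G_n)$ in the basis $K_{\bn^+}$ for large $n$. These define the stable graded centre.
\end{proof}

\begin{corollary}\label{co:Matrices}---
Evaluation at the pairs of operators $(x,F)$ on $\ko_\xi$ defines a surjective ring homomorphism
$$R[\Mat_n\times\Mat_n]^{\GL_n}\lra\kc(G_n).$$
For every commutative ring $R'$ in which $p$ is invertible, the centre of $R'[G_n]$ is generated over $R'$ by the $c_{f,m}$ with $m|f|\leq n$. It also has a generating set whose size is bounded in terms of $n$ alone.
\end{corollary}

\begin{proof}
The ring of invariants is generated by the coefficients of the characteristic polynomials of words in the two matrices \cite{Donkin}, and it is finitely generated already over $\IZ$ \cite{Seshadri}. A word in $x$ and $F$ equals some $x^jF^d$. For $d\geq1$ its coefficients are tautological traces. For $d=0$ they are regular functions on $H$, and hence trace functions of Frobenius structures on the trivial line bundle. So the image is $\kt_n$. Finally, the centre of a group ring commutes with base change.
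\end{proof}

\begin{remark}---
For $q>0$, the relation $FxF^{-1}=x^q$ is that of the tame Weil group of a local field with residue field $\IF_q$. Thus Corollary \ref{co:Matrices} identifies $\Spec\kc(G_n)$ with the Zariski closure, over $R$, of an explicit finite set of semisimplified tame Langlands parameters.
\end{remark}

\begin{remark}---
The role that the alternating character has in \cite{LS} is taken here by the unipotent elements. The hook content formula and (\ref{eq:U}) give
$$U\cdot\sum_{m\geq0}z^mh_m(W_0)=\sum_{n\geq0}\big[\det(1-\eps zF\,|\,\ko_\xi)\big].$$
Furthermore, $h_m(W_0)$ is the sum of the $P_\bn$ of degree $m$ with $\bn$ supported at $0$. By (\ref{eq:leading}), the function $\tr(F|\Lambda^m\ko_\xi)$ therefore corresponds, modulo $\kc^{\leq m-1}(G_n)$, to $q^{\binom{m+1}2-nm}$ times the sum of all unipotent $g$ with $\rk(g-1)=m$.
\end{remark}

\end{document}
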